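\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T2A,OT1]{fontenc}
\usepackage{hyperref}
\DeclareSymbolFont{cyrillic}{T2A}{cmr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrillic}{216}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\pb}{{\overline{\mathfrak{p}}}}
\newcommand{\fl}{\mathfrak{l}}
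\newcommand{\Tb}{\overline{T}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ch}{char}

\begin{document}

\title[A $p$-converse theorem over ring class fields]{Tame deformations of Heegner points and a $p$-converse theorem over ring class fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve, and let $p$ be an odd prime that splits in an imaginary quadratic field $K$ satisfying the Heegner hypothesis. We show that Selmer rank one implies analytic rank one for the twists of $E/K$ by a large class of ring class characters of $p$-power order, including all finite order characters of the anticyclotomic $\Z_p$-extension. Nothing is assumed about $E[p]$ or about the reduction of $E$ at $p$.

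The result comes from the integral main conjecture for the $p$-adic $L$-function of Bertolini--Darmon--Prasanna, which we prove in the same generality. At multiplicative primes we also obtain the Heegner point main conjecture, with its exceptional factor, without the auxiliary hypotheses in Castella's theorem. For irreducible $E[p]$ we use a divisibility due to Fouquet--Wan.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $E/\Q$ be an elliptic curve of conductor $N$, with newform $f=\sum a_nq^n$, and let $p$ be an odd prime. Let $K$ be an imaginary quadratic field of discriminant $-D_K$ in which $p=\pp\pb$ splits, and assume that
\begin{equation}\label{Heeg}
\text{each prime $q\mid N$ splits in $K$, or else ramifies in $K$ and has $q\Vert N$, $a_q=-1$.}\tag{Heeg}
\end{equation}
There are no other standing hypotheses. Call a ring class character $\chi$ of $K$ \emph{allowable} if its order is a power of $p$, and each prime $\ell\neq p$ dividing its conductor is prime to $N$ and either splits in $K$ or has $p\nmid a_\ell$. For instance, if $K_\infty/K$ is the anticyclotomic $\Z_p$-extension, then every finite order character of $\Gamma=\Gal(K_\infty/K)$ is allowable.

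\begin{thm}\label{thm:conv}
For every allowable $\chi$, the Bloch--Kato Selmer group $\rH^1_f(K,V_pE\otimes\chi)$ is nonzero, and
\[
\dim\rH^1_f(K,V_pE\otimes\chi)=1\quad\Longrightarrow\quad\ord_{s=1}L(E/K,\chi,s)=1.
\]
\end{thm}

This gives a $p$-converse theorem in which the rank can be arbitrarily large.

\begin{cor}\label{cor:L}
Let $L/K$ be a finite abelian extension all of whose characters are allowable, for example a layer of $K_\infty$. If $\mathrm{corank}_{\Z_p}\Sel_{p^\infty}(E/L)\leq[L:K]$, then
\[
\mathrm{rank}_\Z E(L)=\ord_{s=1}L(E/L,s)=[L:K]\qquad\text{and}\qquad\#\Sha(E/L)<\infty.
\]
\end{cor}

\begin{proof}
By Theorem~\ref{thm:conv}, each character of $\Gal(L/K)$ has Selmer rank one, hence analytic rank one. The Gross--Zagier formula \cite{YZZ} and Kolyvagin's theorem, in the form \cite[Thm.~3.2]{Nek07}, give the rest.
\end{proof}

\begin{rem}
Suppose that $\Sel_{p^\infty}(E/\Q)$ has corank one. By \cite{DD,FH} there is a field $K$ as above with $L(E^K,1)\neq0$, and the case $L=K$ gives $\ord_{s=1}L(E,s)=1$. So Theorem~\ref{thm:conv} contains Castella's $p$-converse \cite[Thm.~1.1]{Cas}, for all $E$ and all odd $p$. This special case has already been announced by OpenAI \cite{OA}; the new cases are those with $\chi\neq1$.
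\end{rem}

Put $\Lambda=\Z_p[\![\Gamma]\!]$. Let $X_\pp$ be the Pontryagin dual, with the contragredient action, of the group of classes in $\rH^1(K_\infty,E[p^\infty])$ that are locally trivial at every prime not above $\pp$. Let $\cW$ be the completion of $\Z_p^{\rm nr}$, and let $\cL_\pp(f)\in\Lambda_\cW=\cW[\![\Gamma]\!]$ be the square-root $p$-adic $L$-function of \cite{BDP,Hsi}, normalized as in \S\ref{ss:L}. Theorem~\ref{thm:conv} rests on the main conjecture for this function.

\begin{thm}\label{thm:BDP}
The module $X_\pp$ is $\Lambda$-torsion, and $\ch_\Lambda(X_\pp)\Lambda_\cW=(\cL_\pp(f)^2)$.
\end{thm}

Suppose now that $p\Vert N$. Fix a parametrization $\pi:X_0(N)\to E$ with $\pi(\infty)=0$, and let $c_\pi$ be its Manin constant. The Heegner points of conductor $p^n$ ($n\geq 1$), multiplied by $a_p^{-n}$, are norm-compatible \cite{BD}. They define a class
\[
\mathbf{z}_\infty\in\check S_p:=\varprojlim_{L\subset K_\infty}\varprojlim_r\Sel_{p^r}(E/L).
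\]
Let $X$ be the dual of $\Sel_{p^\infty}(E/K_\infty)$, and let $\gamma_\pp$ generate the decomposition group of $\pp$ in $\Gamma$. Put $e_p=\gamma_\pp-1$ if $a_p=1$, and $e_p=1$ if $a_p=-1$.

\begin{thm}\label{thm:HP}
If $p\Vert N$, then $X$ and $\check S_p$ have $\Lambda$-rank one, and
\[
(c_\pi e_p)^2\,\ch_\Lambda(X_\tors)=\ch_\Lambda\bigl(\check S_p/\Lambda\mathbf{z}_\infty\bigr)^2.
\]
\end{thm}

\begin{rem}
In \cite[Thm.~1.3]{Cas} it is assumed that $p>3$, that $E[p]$ is irreducible and ramified at a prime nonsplit in $K$, and that $E(\Q_p)[p]=0$, and there are conditions on $D_K$ and on the prime $2$. None of this is needed here. The two formulas agree when $p\nmid c_\pi$ and $\gamma_\pp$ generates $\Gamma$. If $\pp$ splits in $K_\infty$, which requires $p$ to divide the class number of $K$, the exceptional factor has to be taken to be $\gamma_\pp-1$.
\end{rem}

To prove that $\ch_\Lambda(X_\pp)$ divides $\cL_\pp(f)^2$, we add variables given by tamely ramified ring class characters until the fine Selmer group vanishes in codimension one. The divisibility then follows from an identity between $2\times2$ matrices. This needs no norm-compatible system in the $p$-direction, which is why the reduction type plays no role.

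Equality is then a question about $\lambda$-invariants, and depends only on $E[p]$ and $K$. For reducible $E[p]$ we use theorems of Rubin and Hida. For irreducible $E[p]$ we first obtain equality over an auxiliary field $K'$, by raising the level at a prime ramified in $K'$, and then carry it from $K'$ to $K$ with the Gross--Zagier formula.

The step over $K'$ quotes a theorem from the preprint \cite{FW}, stated below as Theorem~\ref{thm:FW}. The first divisibility and the reducible case do not depend on it. We do not treat $p=2$, primes $p$ nonsplit in $K$, or characters that are not allowable.

\subsection{Relation to previous works}

At multiplicative primes, $p$-converse theorems were obtained by Skinner--Zhang \cite{SZ}, Venerucci \cite{Ven} and Castella \cite{Cas}, and for reducible $E[p]$ by Keller--Yin \cite{KY}. The converse over $\Q$ at every prime is announced in \cite{OA}; see the account by Burungale--Tian \cite{BT}. We do not use that result, but we borrow from its method as described in \cite{BT}. This includes deformation along tame ring class characters, the obstruction to lifting a Selmer class (Proposition~\ref{prop:obs} extends it to points of a family), the formula of Lemma~\ref{lem:log}, and the comparison of orders of vanishing in a tame variable. Ultrafilter limits were used earlier in this subject by Sweeting \cite{Swe}.

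Theorem~\ref{thm:BDP} was known under additional hypotheses at good ordinary primes \cite{BCS,YZ}, at multiplicative primes \cite{Cas-err}, and at Eisenstein primes of good or multiplicative reduction \cite{CGLS,CGS,KY}. For results at supersingular and at potentially ordinary primes, see \cite{CLW} and \cite{KY2,LN}. Castella--Sano \cite{CS} prove an equivariant version over ring class $p$-extensions at certain good primes. Theorem~\ref{thm:HP} is the multiplicative form of Perrin-Riou's conjecture \cite{PR}.

The comparison of $\lambda$-invariants is the method of Greenberg--Vatsal \cite{GV}, and \S\ref{ss:Eis} follows \cite{CGLS}. Lowering Selmer ranks by raising the level is an idea taken from W.~Zhang \cite{Zha}. Factorizations over a biquadratic field are used, in other ways, in \cite{BCS,OA}.

\section{Heegner points and Selmer complexes}

\subsection{Setting}

The proofs pass through forms congruent to $f$. So let $g=\sum a_nq^n$ be any newform of even weight $k$ on $\Gamma_0(N)$ satisfying \eqref{Heeg}, where the condition at ramified primes now reads $a_q=-q^{k/2-1}$. We take $k=2$ unless stated otherwise.

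Fix embeddings of $\overline\Q$ in $\mathbf C$ and $\overline\Q_p$, the second inducing $\pp$, and let $\cc$ be complex conjugation. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, enlarged whenever necessary, with uniformizer $\varpi$. From now on $\Lambda=\cO[\![\Gamma]\!]$, and $\cW$ is the completion of $\cO^{\rm nr}$. We write $\doteq$ for equality up to a unit.

Let $(\rho,V)$ be the Galois representation of $g$, twisted to have determinant the cyclotomic character $\cyc$. Let $T$ be a stable lattice and $\Tb=T/\varpi T$. Inertia at a prime dividing $D_K$ acts on $T$ through a pro-$p$ group, so $\rho(G_K)=\rho(G_\Q)$. Thus $V$ is absolutely irreducible over $K$, and so is $\Tb$ if it is irreducible over $\Q$.

We also fix a ring class character $\eta$, of conductor $m$ prime to $NpD_K$, of one of two types:
\begin{itemize}
\item[(A)] $\eta$ is allowable (read $p\nmid a_\ell$ as $a_\ell\in\cO^\times$);
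\item[(B)] $\eta$ cuts out $KK'$, where $K'$ is an imaginary quadratic field in which all primes dividing $2NpD_K$ split.
\end{itemize}
Let $\kappa:G_K\to\Lambda^\times$ be $\eta$ times the tautological character. For a prime $\ell$ put
\[
P_\ell(Y)=1-a_\ell\ell^{-k/2}Y+\mathbf{1}_{\ell\nmid N}\,\ell^{-1}Y^2.
\]

\subsection{$p$-adic $L$-functions}\label{ss:L}

Let $\mathcal Y$ be the part of the ordinary locus of $X_0(N)_{/\cW}$ where the $p$-part of the level structure is the canonical subgroup. It is smooth and contains $\infty$. Let $\varphi:\mathcal Y\to\mathcal Y$ be the quotient by the canonical subgroup of order $p$. Write $K[c]$ for the ring class field of conductor $c$. For $c$ prime to $NpD_K$, choose compatible Heegner points $x_{c,n}\in X_0(N)(K[cp^n])$ of conductor $cp^n$, lying in $\mathcal Y$, with $\varphi(x_{c,n+1})=x_{c,n}$. The conjugates of $x_{c,0}$ are canonical lifts. Those of $x_{c,n}$ are the points of the same residue discs whose Serre--Tate parameter $\mathsf t$ is a primitive $p^n$-th root of unity.

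Let $F$ be a $p$-adic modular form of weight zero over $\cW$, that is, a function on $\mathcal Y$, with $U_pF=0$. Its expansions on these discs are the Amice transforms of measures on $\Z_p^\times$. Together they form an element $\cL_c(F)\in\cW[\![\Gal(K[cp^\infty]/K)]\!]$, linear in $F$ (see \cite[\S3]{CH}). If $\chi$ has finite order and the $p$-part of its conductor is $p^n$, then
\begin{equation}\label{eq:meas}
\chi(\cL_c(F))=\mathfrak g(\chi)^{-1}\sum_{\sigma\in\Gal(K[cp^n]/K)}\chi^{-1}(\sigma)F(x_{c,n}^\sigma).
\end{equation}
Here $\mathfrak g(\chi)$ is the local Gauss sum at $\pp$, equal to $1$ if $n=0$. We ignore factors $\#\cO_K^\times$, which are prime to $p$. For any even $k$, put
\[
F_g=\sum_{p\nmid n}a_nn^{-k/2}q^n,\qquad\cL=\cL(g,K,\eta)=\kappa(\cL_m(F_g))\in\Lambda_\cW,
\]
and set $\cL_\pp(f)=\cL(f,K,1)$. Up to a unit and a change of variable, $\cL$ is the element of \cite[Thm.~A]{Hsi}. By \cite[Thm.~B]{Hsi},
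\begin{equation}\label{eq:mu}
\cL(g,K,1)\not\equiv0\pmod\varpi\qquad\text{if $\Tb$ is irreducible.}
\end{equation}

For $\ell\nmid cNpD_K$, the norm relations for Heegner points show that the projection of $\cL_{c\ell}(F_g)$ to level $c$ is
\begin{equation}\label{eq:norm}
(a_\ell-\Fr_\fl-\Fr_\fl^{-1})\cL_c(F_g)\ \text{ if $\ell=\fl\overline\fl$ splits},\qquad a_\ell\cL_c(F_g)\ \text{ if $\ell$ is inert}.
\end{equation}

Let $\log_g$ be the $p$-adic logarithm on $J_0(N)$ attached to $g\,dq/q$. The next lemma is the formula of \cite{BDP}, for arbitrary level at $p$.

\begin{lem}\label{lem:log}
With $\chi$ as in \eqref{eq:meas},
\[
\chi(\cL_c(F_g))=e(\chi)\sum_\sigma\chi^{-1}(\sigma)\log_g(x_{c,n}^\sigma-\infty),
\]
where $e(\chi)=\mathfrak g(\chi)^{-1}$ if $n>0$, and $e(\chi)=P_p(\chi(\Fr_\pp))\neq0$ if $n=0$.
\end{lem}

\begin{proof}
Put $G(x)=\log_g(x-\infty)$. By the N\'eron mapping property, $G$ is analytic on each residue disc of $\mathcal Y$. On such a disc, $p$-depletion is the projector $H(\mathsf t)\mapsto H(\mathsf t)-p^{-1}\sum_{\zeta^p=1}H(\zeta\mathsf t)$. It commutes with $\mathsf t\,d/d\mathsf t$ and kills constants, so it sends $G$ to $F_g$. If $x$ has parameter $\mathsf t$, the points with parameters $\zeta\mathsf t$ form the divisor $U_p(\varphi x)$ when $p\mid N$, and $T_p(\varphi x)-\varphi^2x$ otherwise. Hence
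\[
F_g=G-a_pp^{-1}G\circ\varphi+\mathbf 1_{p\nmid N}\,p^{-1}G\circ\varphi^2.
\]
If $n>0$, the last two terms contribute nothing to \eqref{eq:meas}, because $\varphi$ lowers the conductor. If $n=0$, then $\varphi$ acts as $\Fr_\pp$, and $e(\chi)\neq0$ by the Weil bounds.
\end{proof}

\subsection{Selmer complexes}\label{ss:Sel}

Put $\bT=T\otimes\Lambda(\kappa^{-1})$, for any even $k$. Let $\Sigma$ consist of the primes of $K$ dividing $Npm$, together with finitely many conjugate pairs of split primes that generate the class group. At $v\in\Sigma$ with $v\nmid p$ we use the unramified local condition
\[
U_v=[\bT^{I_v}\xrightarrow{\Fr_v-1}\bT^{I_v}]\longrightarrow\RG(K_v,\bT).
\]
If $v$ is inert, both sides are acyclic, by (A) or (B). Suppose that $v\mid q$ is ramified. Then a Frobenius lift has eigenvalues $-q$ and $-1$ on $\bT$, and the first eigenline is $\bT^{I_v}$. So $U_v$ modulo $\varpi$ is computed by the $1$-eigenspace of Frobenius on $\Tb$. It follows that $U_v$ is its own orthogonal complement, that it reduces to the unramified condition for $\Tb$, and that this condition is exact on subquotients of $\Tb$.

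For $a,b\in\{0,\emptyset\}$, let $C_{a,b}$ be the Selmer complex \cite{Nek06} with these conditions away from $p$, and with conditions $a$ at $\pp$ and $b$ at $\pb$. Here $0$ means strict and $\emptyset$ means relaxed. Over the residue field, $C_{0,\emptyset}$ has Euler characteristic zero, no $\rH^0$ (it is strict at $\pp$) and no $\rH^3$ (it is relaxed at $\pb$). So $C_{0,\emptyset}$ is represented by a square matrix in degrees $1$ and $2$. Let
\[
\cD=\cD(g,K,\eta)\in\Lambda
\]
be its determinant, which is well defined up to a unit.

The induction of $\bT$ to $G_\Q$ is symplectic, so its local Tate pairings on $\rH^1$ are symmetric. At $p$ this gives a pairing between $\rH^1(K_\pp,\bT)$ and $\rH^1(K_\pb,\bT)$. After any base change, classes $x,y\in\rH^1(C_{\emptyset,\emptyset})$ satisfy the reciprocity law
\begin{equation}\label{eq:rec}
\langle\loc_\pp x,\loc_\pb y\rangle+\langle\loc_\pp y,\loc_\pb x\rangle=0.
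\end{equation}

For $v\mid p$ the group $\rH^2(K_v,\bT)$ is finite. Indeed, a character of $\Gamma$ that is de Rham at $v$ comes from a unitary algebraic Hecke character, so its Frobenius weight is $0$, whereas the $G_{K_v}$-stable lines in $V$ have negative weight. By Poitou--Tate duality, for $g=f$ and $\eta=1$ the module $X_\pp$ therefore agrees with $\rH^2(C_{0,\emptyset})$ at all primes of $\Lambda$ of height at most one. So Theorem~\ref{thm:BDP} asserts that $\cD\doteq\cL^2\neq0$.

\subsection{Congruences}

If $\cD$ and $\cL$ are both nonzero modulo $\varpi$, put $\delta(g,K,\eta)=\lambda(\cD)-2\lambda(\cL)$, where $\lambda$ is the Iwasawa $\lambda$-invariant.

\begin{lem}\label{lem:cong}
Consider pairs $(g,\eta)$ with $\eta$ of type {\rm(A)}, allowing any even weight when $\eta=1$. The nonvanishing of $\cL$ modulo $\varpi$, that of $\cD$, and the value of $\delta$ depend only on $K$ and on the semisimplification of $\Tb$.
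\end{lem}

\begin{proof}
For a split prime $\ell=\fl\overline\fl\neq p$, let $\sigma_\fl\in\Gamma$ be the Frobenius. It has infinite order, so $P_\ell(\sigma_\fl)$ and $P_\ell(\sigma_{\overline\fl})=P_\ell(\sigma_\fl^{-1})$ are nonzero modulo $\varpi$ and have the same $\lambda$-invariant. Suppose that $\eta=1$. Relaxing the local conditions above $\ell$ multiplies $\cD$ by the product of these two elements. Deleting the terms of $F_g$ with $\ell\mid n$ multiplies $\cL$ by one of them, because $q\mapsto q^\ell$ acts on Heegner points by a Frobenius above $\ell$. Doing both leaves $\delta$ unchanged.

Given two congruent forms, do this at all split primes $\ell\neq p$ dividing either level. By \S\ref{ss:Sel}, each determinant modulo $\varpi$ is then the product of the determinants attached to the constituents of $\Tb$. The two $q$-expansions are congruent, except at ramified primes $r$ dividing just one of the levels. For such an $r$, the form of level prime to $r$ has $P_r\equiv(1+Y/r)(1+Y)$, and we replace its $F(q)$ by $F(q)+F(q^r)$. This multiplies $\cL$ by $2$, since the prime above $r$ splits completely in $K_\infty$. The case $\eta=1$ follows.

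A character $\eta$ of type (A) is trivial modulo $\varpi$, and its Euler factors at the primes dividing $m$ are trivial. The split primes $\ell\mid m$ satisfy $\ell\equiv1\pmod p$. So, by \eqref{eq:norm}, passing from $1$ to $\eta$ has the same effect modulo $\varpi$, up to units, as the two operations above at these primes. The inert primes dividing $m$ contribute units.
\end{proof}

\section{Tame deformations}

\subsection{Families}

Fix a nonprincipal ultrafilter on the positive integers. Limits over $j$, and the words ``almost all $j$'', refer to it.

A \emph{datum} $\tau$ is a sequence of primes $\ell_j=\fl_j\overline\fl_j\equiv1\pmod{p^j}$, split in $K$ and outside $\Sigma$, with characters $\tau_j:\Gal(K[\ell_j]/K)\to\Z/p^j$ that are surjective on inertia, such that
\[
\lim\kappa(\Fr_{\fl_j})=1,\qquad a(\tau):=\lim a_{\ell_j}\neq2.
\]
A \emph{family} $Q$ is a list of $n\geq0$ data $\tau^{(i)}$ whose primes are distinct for each $j$. Put
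\[
R=\Lambda[\![t_1,\dots,t_n]\!],\qquad R_j=R/\bigl((1+t_i)^{p^j}-1\bigr)_i,\qquad\kappa_j=\kappa\prod_i(1+t_i)^{\tau_j^{(i)}}.
\]
Let $\Sigma_j$ consist of $\Sigma$ and the $2n$ \emph{auxiliary} primes. Form the Selmer complexes of $T\otimes R_j(\kappa_j^{-1})$ as before, relaxed at the auxiliary primes.

Represent the global, local and Selmer complexes by minimal complexes of free $R_j$-modules. Their ranks are bounded, since only $2n$ primes have been added. Every finite quotient of $R$ is a quotient of $R_j$ for large $j$. We may therefore take the limits of the matrices of the differentials, localization maps and duality pairings. This gives perfect complexes over $R$, still written $C_{a,b}$, which agree over any finite quotient of $R$ with the $j$-th ones for almost all $j$. At $v\in\Sigma$, the limit local complex is that of a continuous representation of $G_{K_v}$. At an auxiliary prime, it is the Koszul complex on $\Fr-1$ and $t_i$.

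Let $\cD_Q\in R$ be the determinant of $C_{0,\emptyset}$. Let $\cL_Q$ be the limit of $\kappa_j(\cL_{c_j}(F_g))$, where $c_j=m\prod_i\ell_j^{(i)}$. It lies in $R^*=R\hat\otimes\cW^*$, where the discrete valuation ring $\cW^*$ is the $\varpi$-adic completion of the ultrapower of $\cW$. This ring is faithfully flat over $R$. Suppose that $Q'$ is obtained from $Q$ by adding one datum $\tau$, with variable $t$. By \eqref{eq:norm} and the Euler factors at $\fl_j$ and $\overline\fl_j$,
\begin{equation}\label{eq:spec}
\cL_{Q'}|_{t=0}\doteq e_\tau\cL_Q,\qquad\cD_{Q'}|_{t=0}\doteq e_\tau^2\cD_Q,\qquad e_\tau=a(\tau)-u-u^{-1},
\end{equation}
where $u=\lim\kappa_j(\Fr_{\fl_j})\in R$. At $t_1=\dots=t_n=0$ we have $e_\tau=a(\tau)-2\neq0$.

Let $\xi$ be a prime of $R$, with residue field $\Bbbk$. The group $\bG=\prod_jG_K$ acts on $W=T\otimes\Bbbk$ through $\lim\rho\kappa_j^{-1}$. Call $\xi$ \emph{regular} if the auxiliary local complexes are acyclic over $\Bbbk$ and one of the following holds:
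\begin{itemize}
\item $\Bbbk$ has characteristic $0$, and $\rH^0(K_v,W)=0$ for both $v\mid p$;
\item $\Bbbk$ has characteristic $p$, and $\lim\kappa_j:G_{K_v}\to\Bbbk^\times$ has infinite order for all split $v\in\Sigma$.
\end{itemize}
At a regular prime, each $U_v\otimes\Bbbk$ computes unramified cohomology and is its own orthogonal complement. So $\Sel_{a,b}(\xi):=\rH^1(C_{a,b}\otimes\Bbbk)$ is the subspace of the limit global cohomology cut out by the local conditions. Moreover, Poitou--Tate duality holds over $R_\xi$ with no error term:
\begin{equation}\label{eq:dual}
\mathrm{RHom}(C_{a,b},R_\xi)[-3]\simeq C_{b^\perp,a^\perp}\otimes R_\xi.
\end{equation}
In particular $\dim\Sel_{\emptyset,\emptyset}(\xi)=2+\dim\Sel_{0,0}(\xi)$. When $n=0$, every height one prime is regular.

\subsection{Two consequences of duality}

Let $B$ be the localization, at a regular prime $\xi$, of a quotient domain of $R$ in which $\cD_Q\neq0$. In this subsection all complexes are taken over $B$. For $v\mid p$ the local complex is then $H_v[-1]$, with $H_v$ free of rank two.

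\begin{lem}\label{lem:square}
Suppose that $\Sel_{0,0}(\xi)=0$. Then $M=\rH^1(C_{\emptyset,\emptyset})$ is free of rank two, and $\loc_\pp:M\to H_\pp$ is $a$ times an isomorphism, for some $a\in B$ with $a^2\doteq\cD_Q$. In particular, $\dim\Sel_{0,\emptyset}(\xi)$ is $0$ or $2$.
\end{lem}

\begin{proof}
By \eqref{eq:dual}, $C_{\emptyset,\emptyset}\simeq M[-1]$ with $M$ free of rank two, and $M\to H_\pp\oplus H_\pb$ is injective modulo $\xi$. Let $A_1,A_2$ be the matrices of the two localizations, in dual bases. Then $\det A_1\doteq\cD_Q$. By \eqref{eq:rec}, ${}^tA_1A_2$ is a multiple of $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Since ${}^tA_1JA_1=(\det A_1)J$, we get $A_2=bJA_1$ for some $b\in\mathrm{Frac}(B)$.

If some entry of $A_1$ is a unit, then $b\in B$, and injectivity modulo $\xi$ forces $A_1$ to be invertible. Otherwise $A_2$ is invertible, so $b^{-1}\in B$ and $A_1=b^{-1}J^{-1}A_2$.
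\end{proof}

\begin{lem}\label{lem:PT}
Suppose that $B$ is a discrete valuation ring. Let $H_\pp^+\subset H_\pp$ and $H_\pb^+\subset H_\pb$ be mutually orthogonal direct summands of rank one, and denote these local conditions by $+$. If $S=\rH^1(C_{+,+})$ is nonzero, then $S$ and $\rH^2(C_{+,+})$ have rank one, and
\[
\ord_B\cD_Q=\len\rH^2(C_{+,+})_\tors+2\len(H_\pp^+/\loc_\pp S).
\]
\end{lem}

\begin{proof}
As $\rH^1(C_{0,\emptyset})=0$, the module $S$ embeds in $H_\pp^+$, and we have exact sequences
\begin{gather*}
0\to H_\pp^+/\loc_\pp S\to\rH^2(C_{0,+})\to\rH^2(C_{+,+})\to0,\\
0\to H_\pb/H_\pb^+\to\rH^2(C_{0,+})\to\rH^2(C_{0,\emptyset})\to0.
\end{gather*}
The first computes the torsion of $\rH^2(C_{0,+})$. By duality, its torsion-free quotient is $\mathrm{Hom}(S,B)$, and the map from $H_\pb/H_\pb^+$ to this quotient is the transpose of $\loc_\pp:S\to H_\pp^+$. Now take lengths in the second sequence.
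\end{proof}

\subsection{Obstructions}

Let $K^{\rm Ku}$ be the field generated over $K^{\rm ab}$ by all $p$-power roots of elements of $K$. Given $Q$, let $L_j$ be the field generated over $K(\mu_{p^j})$ by the $p^j$-th roots of the $\Sigma_j$-units. Fix $\delta_0\in G_K$ with $\cyc(\delta_0)=-1$.

\begin{lem}\label{lem:data}
{\rm(a)} For every $u\in\mathrm{SL}_2(\cO)$ there is $\sigma_0\in G_{K^{\rm Ku}}$ with $\tr(\rho(\sigma_0)u)\neq2$.

{\rm(b)} Let $\phi_j\in G_{L_j}$ satisfy $\kappa(\phi_j)=1$ and $\lim\tr\rho(\phi_j)\neq2$. There is a datum $\tau$ such that $\Fr_{\fl_j}$ agrees with $\phi_j$ on any prescribed finite extension, and $\tau_j$ vanishes on the decomposition groups at $\Sigma_j$.

{\rm(c)} There is a datum $\tau$ with $\tau_j(\Fr_v)=\pm1$ for all split $v\in\Sigma$.
\end{lem}

\begin{proof}
(a) Suppose that $\rho(G_{K^{\rm Ku}})=1$. Then $\rho(G_{K^{\rm ab}})$ is abelian and normal in $\rho(G_K)$, hence diagonalizable. Each of its elements is conjugate to its $(1+p)$-th power, so it is finite. Then $\rho$ has finite projective image, which its Hodge--Tate weights forbid.

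So the normal subgroup $\rho(G_{K^{\rm Ku}})$ is nontrivial, and acts semisimply and without invariants on $V$, hence on $\mathrm{End}(V)$ by left multiplication. The identity is therefore a linear combination of the elements $\rho(\sigma_0)-1$. If all the traces in (a) were $2$, this would give $2=\tr u=0$.

(b), (c) Choose $\fl_j$ of degree one by Chebotarev's theorem. Since $\Sigma$ generates the class group, there is an idele class character $\nu$ with values in $\Z/p^j$, unramified outside $\fl_j$, equal to a discrete logarithm on $\cO_{\fl_j}^\times$ and to $b_v\ord_v$ at $v\in\Sigma_j$, provided that the sum of these local characters vanishes on the $\Sigma_j$-units. This condition prescribes $\Fr_{\fl_j}$ in
\[
\Gal(L_j/K(\mu_{p^j}))=\mathrm{Hom}(\cO_{K,\Sigma_j}^\times,\mu_{p^j}).
\]
Take $\tau_j=\nu-\nu^\cc$, which is a ring class character because $p$ is odd. For (b), let all $b_v$ be $0$. For (c), let $b_v=1$ for one prime of each split pair in $\Sigma$, and $b_v=0$ otherwise. As $\delta_0$ acts by $-1$ on the group above, the prescribed element lifts to some $\sigma_j\in G_{K^{\rm ab}}$. Use $\phi_j=\sigma_0\sigma_j$, with $\sigma_0$ given by (a) for $u=\lim\rho(\sigma_j)$.
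\end{proof}

Now let $\xi$ be regular, with $t_i\notin\xi$ for some $i$. Call a new datum $\tau$ \emph{admissible} if $e_\tau\notin\xi$ and $\tau_j$ vanishes on the decomposition groups at $\Sigma_j$. Adding admissible data and setting their variables to zero does not change the complexes over $\Bbbk$.

Let $W'$ be an irreducible constituent of $W$. Thus $W'=W$, unless $\Bbbk$ has characteristic $p$ and $\Tb$ is reducible; in that case we form the complexes from a constituent of $\Tb$. Impose a strict or relaxed condition at each prime above $p$. Let $x\neq0$ be a class in the resulting Selmer group of $W'$, and let $Y$ be the Selmer group of $W'^*(1)$ for the orthogonal conditions. Write $x^\cc(\sigma)=x(\cc\sigma\cc)$. If $W'=W$, we regard $x^\cc$ as a class for $W^\cc\simeq W^*(1)$.

\begin{prop}\label{prop:obs}
To each admissible $\tau$ one can attach a linear form $o_\tau$ on $Y$, with the following properties.
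\begin{itemize}
\item[(i)] If $x$ lifts to the Selmer group of $W'\otimes\Bbbk[\epsilon](1+\epsilon\sum b_\tau\tau)$, for finitely many admissible $\tau$ and $b_\tau\in\Bbbk$, then $\sum b_\tau o_\tau=0$.
\item[(ii)] Let $0\neq y\in Y$, and assume that $y\notin\Bbbk x^\cc$ if $W'=W$. Then $o_\tau(y)\neq0$ for some $\tau$.
\end{itemize}
\end{prop}

\begin{proof}
Let $A=R/\xi$, with maximal ideal $\mathfrak m$. We clear denominators freely. Represent $x$, and each $y$ in a basis of $Y$, by cocycles $x_j,y_j$ on $G_{K,\Sigma_j}$ with coefficients modulo $\mathfrak m^{n_j}$, where $n_j\to\infty$. The local invariants of $x_j\cup y_j$ tend to $0$ in the domain $A$, by orthogonality at $\Sigma$ and by acyclicity over $\Bbbk$ at the auxiliary primes. Since $\Sigma$ generates the class group, after decreasing the $n_j$ we find cochains $\beta_j$ with $d\beta_j=x_j\cup y_j$. In the limit, $x$, $y$ and $\beta$ become functions on $\bG$. We extend the choice of $\beta$ linearly in $y$. For $\phi\in\bG$ with no eigenvalue $1$ on $W'$, put
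\[
h(\phi)=\langle(\phi-1)^{-1}x(\phi),y(\phi)\rangle-\beta(\phi).
\]

(i) Put $\theta=\sum b_\tau\tau$, and let $x+\epsilon x'$ be a lift. Work modulo a fixed power of $\mathfrak m$, for almost all $j$. We have $dx'=-\theta\cup x$, so
\[
w=x'\cup y-\theta\cup\beta
\]
is a $2$-cocycle, and its local invariants sum to zero. At the primes of $\Sigma_j$ we have $\theta=0$, and $x'$ is a cocycle satisfying the local condition. These invariants tend to zero as before.

At a new prime $\fl_j$, let $\phi$ be a Frobenius and $s$ a generator of tame inertia. As $\ell_j\to1$ $p$-adically, $\phi$ and $s$ commute in the finite quotient through which our cochains factor, and the invariant is a unit multiple of $w(s,\phi)-w(\phi,s)$. The cochains $x,y,\beta$ vanish at $s$, and the cocycle relation for $\phi s=s\phi$ gives $(\phi-1)x'(s)=\theta(s)x(\phi)$. So $w(\phi,s)=0$, and $w(s,\phi)$ tends to $\theta(s)h(\phi)$. The computation at $\overline\fl_j$ is the conjugate one. This proves (i), with
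\[
o_\tau(y)=u_\tau\bigl(h(\phi)\pm h(\cc\phi\cc)\bigr),\qquad\phi=(\Fr_{\fl_j})_j,
\]
for some $u_\tau\in\Z_p^\times$ and a sign independent of $\tau$.

(ii) Let $s_j$ be an inertia element with $\tau_j^{(i)}(s_j)=1$, and put $\zeta=(\delta_0s_j\delta_0^{-1}s_j)_j\in\bG$. Its components are trivial on $L_j$ and under $\rho$ and $\kappa$. It acts on $W'$ by $u^{-1}$, and on $W'^\cc$ and $W'^*(1)$ by $u$, where $u=(1+t_i)^2$. Note that $u^2\neq1$ in $\Bbbk$.

Let $\bH=\prod_j(\ker\rho\cap\ker\kappa_j)$. As $\zeta$ is central in $\bG/\bH$, restriction from $\bG$ to $\bH$ is injective on $\rH^1$ for these modules. Also, a nonzero limit class is not a coboundary on $\bG$: otherwise $x_j$ would be a coboundary modulo each power of $\mathfrak m$, for almost all $j$. We claim that the image of
\[
(x,y,x^\cc,y^\cc):\bH\longrightarrow W'\oplus W'^*(1)\oplus W'^\cc\oplus W'^*(1)^\cc
\]
spans the target. The summands are absolutely irreducible, so it is enough that the classes belonging to isomorphic summands be linearly independent. By the action of $\zeta$, the only possible isomorphisms are $W'^\cc\simeq W'^*(1)$ and its conjugate. If $W'=W$, independence is our hypothesis. If $W'$ is a character, there is no such isomorphism, since the mod $p$ cyclotomic character is not the square of a Dirichlet character on inertia at $p$. This proves the claim.

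Let $\sigma=[\sigma_1,\sigma_2]$ with $\sigma_1,\sigma_2\in\bH$. Then $x(\sigma)=y(\sigma)=0$, and $d\beta=x\cup y$ gives
\[
h(\sigma\phi)-h(\phi)=-\beta(\sigma)=\langle x(\sigma_1),y(\sigma_2)\rangle-\langle x(\sigma_2),y(\sigma_1)\rangle.
\]
The same formula holds for the conjugates, with $x^\cc$ and $y^\cc$. By the claim, we can choose $\sigma$ so that $h(\phi)\pm h(\cc\phi\cc)$ changes when $\phi$ is replaced by $\sigma\phi$. Being a commutator in $\bH$, $\sigma$ is trivial on the fields $L_j$.

Take $\sigma_0\in G_{K^{\rm Ku}}$ with $\tr\rho(\sigma_0)\neq2$. Put $\phi=\sigma_0$ in characteristic $0$. In characteristic $p$, where $u$ is transcendental over $\mathbf F_p$, put $\phi=\sigma_0\zeta$. Lemma~\ref{lem:data}(b), applied to $\phi$ and to $\sigma\phi$ with extensions through which all the cochains and their conjugates factor, gives two admissible data. One of them has $o_\tau(y)\neq0$.
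\end{proof}

\begin{prop}\label{prop:gen}
Suppose that $\cD\neq0$, and that $\xi$ is regular with $t_i\notin\xi$ for some $i$. Then $Q$ can be enlarged, by data trivial on the decomposition groups at $\Sigma$, to a family $Q'$ with ring $R'$ such that $\cD_{Q'}\notin\xi R'$.
\end{prop}

\begin{proof}
Add an admissible datum $\tau$, with variable $t$, and replace $\xi$ by $\xi R'$. This prime is again regular. Consider minimal complexes over the discrete valuation ring $(R/\xi)[\![t]\!]_{(t)}$. They show that the dimension of a Selmer group cannot increase, and that it drops if $o_\tau\neq0$ for some $x$ in that group.

If $W$ is reducible, then for each constituent $\Sel_{0,\emptyset}$ and its dual Selmer group $Y$ have the same dimension. So Proposition~\ref{prop:obs} lets us make them vanish. If $W$ is irreducible, the proposition applies whenever $\dim Y\geq2$. So we can arrange that $\Sel_{0,0}=0$ and $\dim\Sel_{0,\emptyset}\leq1$. By \eqref{eq:spec} we have $\cD_{Q'}\neq0$, and Lemma~\ref{lem:square} gives $\Sel_{0,\emptyset}=0$.
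\end{proof}

\subsection{The upper bound}

Let $\chi$ be a finite order character of $\Gamma$, and let $p^r$ be its conductor. Enlarge $\cO$ to contain the values of $\chi$ and $\mu_{p^r}$. Write $R_\chi=\cO[\![t_1,\dots,t_n]\!]$ and $R_{\chi,j}$ for the specializations of $R$ and $R_j$ at $\chi$. The Kummer classes of the divisors $x_{c_j,r}-\infty$, projected to $T$ and corestricted to $K$, give classes $z_j$ with coefficients in $T\otimes R_{\chi,j}(\kappa_j^{-1})$. Let $z$ be their limit. The Euler factors at the primes $v\nmid p$ of $\Sigma$ are nonzero in $R_\chi$, by purity at $t=0$. So after inverting $p$ every class is unramified at these primes, and
\[
z\in\rH^1(C_{\emptyset,\emptyset}\otimes R_\chi[1/p]).
\]

\begin{lem}\label{lem:form}
For all but finitely many $\chi$, there is a morphism from the local complex at $\pp$ over $R_\chi$ to $R^*_\chi[1/p][-1]$ that sends $\loc_\pp z$ to $\cL_Q(\chi)$.
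\end{lem}

\begin{proof}
Let $J_0(N)$ become semistable over a finite extension $L_0$ of $\Q_p$. For all but finitely many $\chi$, some $\sigma$ in the inertia group of $L_0$ has $\chi(\sigma)\neq1$. Fix such a $\chi$. Locally at $\pp$, the characters $\kappa_j$ specialized at $\chi$ all become trivial over one finite Galois extension $L$ of $L_0^{\rm nr}$.

A fixed integer multiplies every $P\in J_0(N)(L)$ into the identity component of the N\'eron model. By semistability, $\sigma$ acts trivially on the special fibre of that component. So $\log_g((\sigma-1)P)$ is bounded independently of $P$. On the local classes in question, restricted to $L$, the element $\sigma$ acts by $\chi(\sigma)$. Hence the logarithm, multiplied by the factor in Lemma~\ref{lem:log}, is an $R_{\chi,j}$-linear map
\[
\rH^1_f\bigl(K_\pp,T\otimes R_{\chi,j}(\kappa_j^{-1})\bigr)\longrightarrow p^{-C}R_{\chi,j}\otimes\cW
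\]
with $C$ independent of $j$. It sends $\loc_\pp z_j$ to the specialization of $\kappa_j(\cL_{c_j}(F_g))$.

Since $R_{\chi,j}$ is the group ring of a finite group over $\cO$, such a map is the same thing as an $\cO$-linear map to $p^{-C}\cW$, and likewise for morphisms of complexes. It extends to $\rH^1$ because $\rH^1/\rH^1_f$ is $\cO$-free, and then to the local complex because $\cO$ is a discrete valuation ring. Now pass to the limit.
\end{proof}

\begin{thm}\label{thm:upper}
If $\cL\neq0$, then $\cD\neq0$, and $\cD_Q$ divides $\cL_Q^2$ in $R^*$ for every family $Q$. In particular, $\cD$ divides $\cL^2$ in $\Lambda_\cW$.
\end{thm}

\begin{proof}
\emph{Step 1: $\cD\neq0$.} Take $n=0$ and $\chi$ of finite order with $\cL(\chi)\neq0$. Then $\loc_\pp z\neq0$ by Lemma~\ref{lem:log}. By \cite[Thm.~3.2]{Nek07}, a nonzero Heegner class spans the Bloch--Kato Selmer group, provided that $g$ does not have CM by a subfield of the field cut out by $\eta\chi$. This proviso holds, since those quadratic subfields ramify only at primes whose squares do not divide $N$. By \eqref{eq:rec} applied with $z$, a class in $\Sel_{0,\emptyset}(\chi)$ is finite at $\pb$. So it is a multiple of $z$ that vanishes at $\pp$, and it is zero. Thus $\cD(\chi)\neq0$.

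\emph{Step 2: reduction to fibres.} By \eqref{eq:spec}, we may enlarge $Q$. Let $\xi_0\subset R$ be generated by the maximal ideal of $\Lambda$. After adding a datum from Lemma~\ref{lem:data}(c), $\xi_0$ is regular. By Proposition~\ref{prop:gen}, we may then assume that $n\geq2$ and $\cD_Q\notin\xi_0$. By Weierstrass preparation in the variables $t_i$, the ring $R^*/(\cD_Q)$ is finite and free over a power series ring over $\cW^*[\![\Gamma]\!]$. A nonzero element of $\cW^*[\![\Gamma]\!]$ has finitely many zeros. So it suffices to show that $\cD_Q(\chi)$ divides $\cL_Q(\chi)^2$ in $R_\chi^*[1/p]$ for infinitely many $\chi$.

\emph{Step 3: the fibres.} Fix $\chi$ as in Lemma~\ref{lem:form}, such that $V\otimes\chi^{\pm1}$ has no inertia invariants at $p$. This excludes finitely many $\chi$, independently of $Q$. Let $\xi\not\ni p$ be a height one prime of $R_\chi$. It contains at most one $t_i$. It is regular: if $\xi=(t_i)$, the Koszul complex is still acyclic, because $a(\tau^{(i)})\neq2$.

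Call $\xi$ \emph{bad} if the divisibility fails after localizing at $\xi$. Suppose that a bad prime exists. Among all enlargements of $Q$ and all their bad primes, choose one with $d=\dim\Sel_{0,0}(\xi)$ minimal.

If $d=0$, then $\loc_\pp z\in aH_\pp$ by Lemma~\ref{lem:square}. By Lemma~\ref{lem:form}, $a$ divides $\cL_Q(\chi)$. As $a^2\doteq\cD_Q(\chi)$, the prime $\xi$ is not bad.

If $d>0$, take $0\neq x\in\Sel_{0,0}(\xi)$. Here $\dim Y=d+2\geq3$. By Proposition~\ref{prop:obs}(ii), choose $\tau'$ with $o_{\tau'}\neq0$. The kernel of $o_{\tau'}$ has dimension at least two, so we can choose $\tau''$ with $o_{\tau''}$ nonzero on it. Add these two data, with variables $t',t''$, and let $B$ be the localization of the new $R_\chi$ at $(\xi,t',t'')$. It is a regular local ring of dimension three. A minimal model of $C_{0,0}\otimes B$ has the form $B^d\to B^{d+2}$.

By Proposition~\ref{prop:obs}(i), $x$ lifts to first order in no nonzero direction of the $(t',t'')$-plane. So the entries of this matrix generate the maximal ideal of the two-dimensional ring $B/\xi B$. They cannot all lie in a principal prime of $B$. Hence every height one prime of $B$ has $\dim\Sel_{0,0}<d$, and none of them is bad. So the divisibility holds over $B$. Setting $t'=t''=0$ and using \eqref{eq:spec}, we see again that $\xi$ is not bad. This contradiction finishes the proof.
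\end{proof}

\section{Iwasawa theory}

In this section we prove the following.

\begin{thm}\label{thm:MC}
Let $g$ have weight two, and let $\eta$ be of type {\rm(A)}. Then $\cD\doteq\cL^2\not\equiv0\pmod\varpi$, and $\cD_Q\doteq\cL_Q^2$ for every family $Q$.
\end{thm}

It is enough to show that $\delta(g,K,1)$ is defined and equal to $0$. Indeed, Lemma~\ref{lem:cong} and Theorem~\ref{thm:upper} then give the first assertion. The quotient $\cL_Q^2/\cD_Q\in R^*$ specializes to $\cL^2/\cD$ by \eqref{eq:spec}, so it is a unit as well.

\subsection{The reducible case}\label{ss:Eis}

\begin{prop}\label{prop:Eis}
If $\Tb$ is reducible, then $\delta(g,K,1)$ is defined and equal to $0$.
\end{prop}

\begin{proof}
Let $\theta_1,\theta_2$ be the Teichm\"uller lifts of the constituents of $\Tb$, and let $S$ be the set of split primes $\ell\neq p$ dividing $N$. The $\theta_i$ are unramified outside $S\cup\{p\}$. The construction of \S\ref{ss:Sel}, applied to $\cO(\theta_i)$, gives $\cD(\theta_i)\in\Lambda$. This is the specialization of the analogous determinant over the $\Z_p^2$-extension of $K$. By duality, the latter generates the characteristic ideal of a twisted component of the $\pp$-ramified Iwasawa module.

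By the two-variable main conjecture (\cite[Thm.~4.1]{Rub}; see also \cite{JLK} and \cite[Ch.~III]{dS}), this ideal is generated by the corresponding branch of Katz's $p$-adic $L$-function. So $\cD(\theta_i)\doteq L(\theta_i)$, the anticyclotomic restriction of that branch. As the conductors are divisible only by split primes, $L(\theta_i)\not\equiv0\pmod\varpi$ by Hida's theorem \cite{Hid}. The functional equation \cite[II.6]{dS} gives $\lambda(L(\theta_1))=\lambda(L(\theta_2))$; call this number $\lambda_0$.

Delete from $F_g$ the terms whose index is divisible by a prime of $S$. Up to the modification at ramified primes made in Lemma~\ref{lem:cong}, the result is congruent to the $p$-adic Eisenstein series
\[
\sum_{(n,pS)=1}\Bigl(\sum_{ab=n}\theta_1(a)a^{-1}\theta_1^{-1}(b)\Bigr)q^n.
\]
Katz's measure is constructed from the values of such series at CM points. The measure attached to this one is, up to a unit, $L(\theta_1)\prod_{\ell\in S}P_\ell'(\sigma_\fl)$, where $P_\ell'(Y)\equiv\prod_i(1-\theta_i(\ell)\ell^{-1}Y)$ (see \cite{Kri} and \cite[\S2.2]{CGLS}). Put $\nu=\sum_{\ell\in S}\bigl(\lambda(P'_\ell(\sigma_\fl))-\lambda(P_\ell(\sigma_\fl))\bigr)$. As in Lemma~\ref{lem:cong}, it follows that $\cL\not\equiv0$ and $\lambda(\cL)=\lambda_0+\nu$.

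On the algebraic side, the determinant relaxed at $S$ is, modulo $\varpi$, the product of those for $\theta_1$ and $\theta_2$. So $\cD\not\equiv0$ and $\lambda(\cD)=2\lambda_0+2\nu$.
\end{proof}

\subsection{An auxiliary field}

For the rest of this section $\Tb$ is irreducible. By \eqref{eq:mu} and Theorem~\ref{thm:upper}, $\delta$ is defined and $\delta\leq0$. The opposite inequality will come from the following case of \cite[Thm.~4.41]{FW}. It is proved there by Eisenstein congruences on $\mathrm{GU}(3,1)$; see \cite{CLW} and its addendum for weight two and square-free level.

\begin{thm}[Fouquet--Wan]\label{thm:FW}
Let $h$ be a newform of even weight $k\geq2$ on $\Gamma_0(N')$, with $p\nmid N'$, whose Hecke polynomial at $p$ has distinct roots. Let $K'$ be an imaginary quadratic field in which $2$ and $p$ split. Assume that:
\begin{itemize}
\item[(i)] the residual representation of $h$ is absolutely irreducible over $K'$;
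\item[(ii)] each prime $q\mid N'$ nonsplit in $K'$ is ramified in $K'$, with $q\Vert N'$ and $a_q(h)=-q^{k/2-1}$, and there is at least one such prime.
\end{itemize}
Over the $\Z_p^2$-extension of $K'$, consider the Selmer group of the self-dual twist of $h$ that is relaxed at one prime above $p$ and strict at the other. After inverting $p$, the characteristic ideal of its dual is divisible by the corresponding two-variable Rankin--Selberg $p$-adic $L$-function $L^{\rm Gr}(h/K')$.
\end{thm}

Up to powers of $p$, this characteristic ideal is generated by the two-variable determinant of $C_{0,\emptyset}$, which specializes to $\cD(h,K',1)$. By the interpolation formulas, $L^{\rm Gr}(h/K')$ specializes to $\cL(h,K',1)^2$ up to a unit of $\Lambda_\cW[1/p]$ (cf.\ \cite{Cas-err}). Conventions differing by inversion on $\Gamma$ do not affect $\lambda$-invariants. So, whenever $\delta(h,K',1)$ is defined,
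\begin{equation}\label{eq:FW}
\delta(h,K',1)\geq0.
\end{equation}

We need Ribet's level raising modulo $\varpi^j$.

\begin{lem}\label{lem:raise}
Let $\ell\nmid Np$ and $e=\pm1$, and suppose that $a_\ell\equiv e(\ell+1)\pmod{\varpi^j}$. Let $\mathcal G$ be the set of weight two newforms $g'$ congruent to $g$, of level dividing $N\ell$ and divisible by $\ell$, with $a_\ell(g')=e$, and with $a_q(g')=-1$ for each $q\mid(N,D_K)$ dividing the level. Let $\mathbb T$ be the reduced $\cO$-algebra generated by the $T_r$, $r\nmid N\ell p$, acting on $\mathcal G$. Then there is a homomorphism $\mathbb T\to\cO/\varpi^j$ with $T_r\mapsto a_r$.
\end{lem}

\begin{proof}
Localize $\rH^1(X_0(N),\cO)$ and $\rH^1(X_0(N\ell),\cO)$ at the maximal ideal of $\Tb$. Let $M$ and $M'$ be the summands on which the Atkin--Lehner involutions satisfy $w_q=1$ for $q\mid(N,D_K)$, and for $M'$ also $w_\ell=-e$. The degeneracy maps give $\alpha=\pi_1^*-e\pi_2^*:M\to M'$. By Ihara's lemma \cite[\S4]{Rib}, $\alpha$ is a split injection. So its adjoint $\alpha^\dagger$ is surjective, and $\alpha^\dagger\alpha=2(\ell+1-eT_\ell)$. The torsion-free module $M'/\alpha M$ involves only forms in $\mathcal G$. It surjects onto $M/\alpha^\dagger\alpha M$, hence onto $\cO/\varpi^j$ with the eigenvalues of $g$.
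\end{proof}

Choose a prime $q'\nmid2NpD_K$ whose Frobenius acts on $\Tb$ as $\cc$ does, so that $a_{q'}\equiv q'+1\equiv0\pmod\varpi$. Choose an imaginary quadratic field $K'$ in which $q'$ ramifies and all primes dividing $2NpD_K$ split. Let $\psi$ and $\psi'$ be the quadratic characters of $K$ and $K'$.

\begin{prop}\label{prop:aux}
We have $\delta(g,K',1)=\delta(g\otimes\psi,K',1)=0$.
\end{prop}

\begin{proof}
We treat $g$; the argument for $g\otimes\psi$ is the same, with no conditions at $q\mid D_K$ in Lemma~\ref{lem:raise}. That lemma gives a congruent form that is new at $q'$, with $a_{q'}=-1$. Transfer it to the definite quaternion algebra ramified at $q'$, and use an Eichler level divisible by $2$. The stabilizers modulo the centre then have order prime to $p$, also for $p=3$. So the space of forms with coefficients in an $\cO[\mathrm{PGL}_2(\Z_p)]$-module is an exact functor of that module. The same holds after localizing at $\Tb$ and fixing the sign at $q'$.

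This functor is nonzero, so it is nonzero on some irreducible mod $p$ representation. Such a representation is $\mathrm{Sym}^{2a}\otimes\det^{-a}$ or its twist by $\det^{(p-1)/2}$. It embeds in the reduction of $\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$ for some even $k$; in the second case, multiply by $X^pY-XY^p$. By exactness and Jacquet--Langlands we get a newform $h$ of weight $k$ and level prime to $p$, whose self-dual twist reduces to $\Tb$ and which satisfies (i) and (ii) of Theorem~\ref{thm:FW}. Moving $h$ in a Coleman family, to a large weight congruent to $k$ modulo $2(p-1)$, we may assume that its two roots at $p$ have different valuations. Now \eqref{eq:FW} and Lemma~\ref{lem:cong} give $\delta(g,K',1)\geq0$.
\end{proof}

\subsection{Changing the field}

Let $M=KK'$, and let $\vartheta$ run over the characters $1,\psi,\psi',\psi\psi'$ of $\Gal(M/\Q)$. Let $S$ be a finite set of primes containing those dividing $NpD_KD_{K'}$, and put $H_\vartheta=\rH^1(G_{\Q,S},V\otimes\vartheta)$. Local cohomology vanishes away from $p$. So $H_\vartheta$ does not depend on $S$, and duality gives $\dim H_\vartheta=1+d_\vartheta$, where $d_\vartheta$ is the dimension of the kernel of $\loc_p$ on $H_\vartheta$.

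\begin{lem}\label{lem:lower}
There is a weight two newform congruent to $g$, satisfying \eqref{Heeg} for $K$ and with all primes of its level split in $K'$, for which all four $d_\vartheta$ are zero.
\end{lem}

\begin{proof}
It suffices to find such a form $g'$ with $d_\vartheta(g')\leq\max(d_\vartheta-1,0)$ for all $\vartheta$, and to iterate. Choose $0\neq x_\vartheta\in H_\vartheta$, with $\loc_px_\vartheta=0$ if $d_\vartheta>0$.

Inertia at $D_K$ and at $q'$ shows that $\rho(G_M)=\rho(G_\Q)$. Since this group contains nontrivial scalars, each $x_\vartheta$ restricts to a homomorphism on $G_M\cap\ker\rho$ whose image spans $V$. A group is not a finite union of cosets of subgroups of infinite index. So there is $\phi\in G_M$ with
\[
\rho(\phi)=\rho(\cc),\qquad x_\vartheta(\phi)\notin(\phi-1)V\quad\text{for all }\vartheta.
\]
Choose primes $\ell_j$, split in $M$, whose Frobenius elements $\phi_j$ tend to $\phi$ in $G_{\Q,S}$, with $a_{\ell_j}\equiv\ell_j+1\equiv0\pmod{\varpi^j}$. Let $\mathbb T_j\to\cO/\varpi^j$ be given by Lemma~\ref{lem:raise} with $e=1$. By \cite{Car} there is a Galois representation $T_j$, free of rank two over $\mathbb T_j$, that specializes to $T/\varpi^j$. On it $\phi_j$ has the residually distinct eigenvalues $1$ and $\ell_j$. Let $Z_{\vartheta,j}$ be the mapping fibre of evaluation at $\phi_j$,
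\[
\RG(G_{\Q,S\cup\{\ell_j\}},T_j\otimes\vartheta)\longrightarrow\bigl(T_j/(\phi_j-1)T_j\bigr)[-1].
\]
It is represented by a square matrix of bounded size in degrees $1$ and $2$. At a form $g'\in\mathcal G$ the local $\rH^1$ at $\ell_j$ vanishes, so the matrix has corank $1+d_\vartheta(g')$.

Now specialize to $\cO/\varpi^j$, pass to the limit and invert $p$. The limit global $\rH^1$ contains $H_\vartheta$ with codimension at most one, since the singular quotient at $\ell_j$ tends to a line. If $d_\vartheta>0$, reciprocity against $x_\vartheta$ shows that the codimension is zero. Evaluation is nonzero on $x_\vartheta$. So the limit matrix has corank at most $\max(d_\vartheta,1)$.

Choose a nonzero minor witnessing this for each $\vartheta$. The product of these four minors is nonzero in $\mathbb T_j$ for some $j$. As $\mathbb T_j$ is reduced, it is nonzero at some $g'\in\mathcal G$, and this form is as required.
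\end{proof}

\begin{prop}\label{prop:transport}
We have $\delta(g,K,1)=0$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:cong} and \ref{lem:lower}, we may assume that all $d_\vartheta$ are zero. We use the indices $i=1,\dots,4$ for the following triples, each of which accounts for two of the characters $\vartheta$:
\[
\begin{array}{c|cccc}
i&1&2&3&4\\\hline
\text{triple}&(g,K,1)&(g,K,\psi'|_{G_K})&(g,K',1)&(g\otimes\psi,K',1)\\
\text{characters}&1,\ \psi&\psi',\ \psi\psi'&1,\ \psi'&\psi,\ \psi\psi'
\end{array}
\]
By Proposition~\ref{prop:aux}, $\cD_i\doteq\cL_i^2$ for $i=3,4$. We shall prove that, at the trivial character $\mathbf 1$,
\begin{equation}\label{eq:four}
\cD_1\cD_2(\mathbf 1)\doteq\cD_3\cD_4(\mathbf 1)\neq0,\qquad\cL_1\cL_2(\mathbf 1)\doteq\cL_3\cL_4(\mathbf 1).
\end{equation}
Granting this, $\cL_1^2/\cD_1$ and $\cL_2^2/\cD_2$ lie in $\Lambda_\cW$ by Theorem~\ref{thm:upper}, and their product is a unit at $\mathbf 1$. So both are units, which proves the proposition.

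\emph{The algebraic identity.} Since $p$ splits completely in $M$, each $H_\vartheta$ maps isomorphically onto one of the two isotropic lines of the hyperbolic plane $\rH^1(\Q_p,V)$. For $i=1,3,4$ we know that $\cD_i\neq0$. By Lemma~\ref{lem:square}, the nonzero map $\loc_\pp$ is then bijective at $\mathbf 1$. So $\cD_i(\mathbf 1)\neq0$, and the two lines belonging to $i$ are distinct. Hence $H_1$ and $H_{\psi\psi'}$ map to one isotropic line, and $H_\psi$ and $H_{\psi'}$ to the other. One of these lines is $\rH^1_f(\Q_p,V)$.

Let $u_\vartheta\in\rH^1(\Q_p,V)$ be the image of a basis of $\det^{-1}\RG(G_{\Q,S},T\otimes\vartheta)\subset H_\vartheta$. Suppose that $\vartheta$ and $\vartheta'$ belong to $i$. By Shapiro's lemma, $\cD_i(\mathbf 1)$ times the Euler factors of $V\otimes\vartheta$ and $V\otimes\vartheta'$ at $S\setminus\{p\}$ equals $u_\vartheta\wedge u_{\vartheta'}$, up to a unit, in a basis of $\det^{-1}\RG(\Q_p,T)$. The Euler factors are nonzero and are the same on both sides of \eqref{eq:four}. By the proportionalities just found,
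\[
(u_1\wedge u_\psi)(u_{\psi\psi'}\wedge u_{\psi'})=(u_1\wedge u_{\psi'})(u_{\psi\psi'}\wedge u_\psi).
\]
This gives the first half of \eqref{eq:four}.

\emph{The analytic identity.} Let $g_i$ be the newform in the $i$-th triple, and let $L_i(s)$ be the complex $L$-function of the triple. Let $y_i$ be the $g_i$-component of the Heegner divisor in Lemma~\ref{lem:log} at $\mathbf 1$, with coefficients in the real Hecke field $\Q(g)$. Then $\cL_i(\mathbf 1)\doteq P_p(1)\log_{g_i}y_i$. In particular, $y_3$ and $y_4$ are nonzero. All four $L_i$ have sign $-1$ and $L_1L_2=L_3L_4$, so $L_1'(1)L_2'(1)=L_3'(1)L_4'(1)$. The explicit Gross--Zagier formula \cite[Thm.~1.1]{CST} reads
\[
L_i'(1)=b_i\cdot8\pi^2(g_i,g_i)\,\hat h(y_i).
\]
Here $(g_i,g_i)$ is the Petersson norm and $\hat h$ is the N\'eron--Tate height. The constant $b_i$ is a product of powers of $2$, of a unit index and of the square root of a discriminant, so it is an algebraic $p$-adic unit.

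The correspondence $\sum_a\psi(a)[z\mapsto z+a/D_K]$ gives an isogeny $\iota$, with rational coefficients, from the abelian variety of $g_4$ to that of $g$. It pulls back $g\,dq/q$ to $\sqrt{-D_K}\,g_4\,dq/q$. Hence $\iota^\sigma=\psi(\sigma)\iota$, and $\iota^\dagger\iota=D_K(g_4,g_4)/(g,g)$ on the $g_4$-component. So $y_4'=\iota y_4$ satisfies
\[
\log_gy_4'=\sqrt{-D_K}\log_{g_4}y_4,\qquad(g,g)\hat h(y_4')=D_K(g_4,g_4)\hat h(y_4).
\]
It follows that $\hat h(y_1)\hat h(y_2)/\hat h(y_3)\hat h(y_4')$ is an algebraic $p$-adic unit.

The points $y_1,y_2,y_3,y_4'$ lie in the $g$-component of $J_0(N)(M)\otimes\Q(g)$, each in the sum of the two $\vartheta$-eigenspaces listed in the table. By the Kummer map, each eigenspace has dimension at most one, and it is zero unless $H_\vartheta$ maps to $\rH^1_f(\Q_p,V)$. So the eigenspaces vanish either for $\{1,\psi\psi'\}$ or for $\{\psi,\psi'\}$. In both cases $y_1$ and $y_2$ are multiples of $y_3$ and $y_4'$, in some order, by scalars $b,b'\in\Q(g)$. The ratio of heights is $(bb')^2$, so $bb'$ is a $p$-adic unit. Taking logarithms gives the second half of \eqref{eq:four}.
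\end{proof}

Propositions~\ref{prop:Eis} and \ref{prop:transport} complete the proof of Theorem~\ref{thm:MC}.

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{thm:BDP}]
By \S\ref{ss:Sel}, this is Theorem~\ref{thm:MC} for $g=f$ and $\eta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HP}]
Take $T=T_pE$, and let $0\to T^+\to T\to T^-\to0$ be the filtration given by Tate uniformization. Fix a height one prime $\xi$ of $\Lambda$, and work over $B=\Lambda_\xi$. For $v\mid p$, let $H_v^+\subset H_v$ be the image of $\rH^1(K_v,T^+\otimes\Lambda(\kappa^{-1}))_\xi$, which is free of rank one. At each finite layer, the Kummer image of the local points is the image of the cohomology of $T^+$.

We claim that $H_v^+$ is a direct summand of $H_v$. The kernel of $\rH^1(K_v,W^+)\to\rH^1(K_v,W)$ comes from $\rH^0(K_v,W^-)$, which vanishes unless $e_p\in\xi$. If $e_p\in\xi$, the kernel is the line spanned by the Tate period $q_E$ in $\rH^1(\Q_p,\Bbbk(1))$. On the other hand, $H_v^+/\xi$ is the line of universal norms. By class field theory it is spanned by $\alpha/\overline\alpha$, where $\alpha\in K$ generates a power of $v$. Both elements have nonzero valuation, so equality of the lines would force a multiplicative relation between them. This is impossible, since $q_E$ is transcendental \cite{BDGP}. The claim follows.

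By Poitou--Tate duality, $\rH^1(C_{+,+})=(\check S_p)_\xi$ and $\rH^2(C_{+,+})=X_\xi$. It remains to compute the local index of $\mathbf z_\infty$; compare \cite[Thm.~2.2]{Cas}. By Kummer theory, $\rH^1(K_\pp,T^+\otimes\Lambda(\kappa^{-1}))$ contains the module $U$ of norm-compatible semi-local units, with an unramified quadratic twist if $a_p=-1$. The valuations at the primes above $\pp$ identify the quotient with $\Lambda/e_p$. Coleman's map $U\hat\otimes\cW\to\Lambda_\cW$ is an isomorphism at height one primes \cite[I.3.7]{dS}. It sends a system of units to the measure attached to the $p$-depleted logarithm of its Coleman power series.

The map $\pi$ sends $\mathcal Y$ into the identity component of the N\'eron model, whose $p$-adic completion over $\cW$ is that of $\mathbf G_m$. So on each Serre--Tate disc, $\pi$ is given by a unit power series. Its values at the $p$-power roots of unity are the Heegner points. These series are therefore the Coleman power series of the Heegner system. Their logarithms are $c_\pi\log_f(x-\infty)$ up to a unit, and the $p$-depletion of this function is $c_\pi F_f$, by the proof of Lemma~\ref{lem:log}. Thus $\loc_\pp\mathbf z_\infty$ lies in $U$ and has Coleman image $c_\pi\cL$, up to a unit. In particular it is nonzero, and
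\[
\len(\check S_p/\Lambda\mathbf z_\infty)_\xi+\len(H_\pp^+/\loc_\pp\check S_p)=\ord_\xi(c_\pi e_p)+\tfrac12\ord_\xi\cD,
\]
by Theorem~\ref{thm:MC}. Comparing with Lemma~\ref{lem:PT} gives the ranks, and the asserted equality at $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The pro-$p$ part of inertia at $\pp$ in any ring class tower embeds in $\Gamma$. So we can write $\chi^{-1}=\eta\chi_1$, with $\chi_1$ a finite order character of $\Gamma$ and $\eta$ of type (A). Take $g=f$.

By Lemma~\ref{lem:data}(a) and (b), there is a datum that is trivial on the decomposition groups at $\Sigma$. The generic point of the corresponding ring $R_{\chi_1}$ is regular. By Proposition~\ref{prop:gen}, we obtain a family $Q$, all of whose data are trivial at $p$, with $\cD_Q(\chi_1)\neq0$. Restrict to a line $t_i=b_it$, with $b_i\in\Z_p$ not all divisible by $p$, on which this power series is still nonzero. Put $B=\cO[\![t]\!]_{(t)}$. Its closed point is regular, since $a(\tau^{(i)})\neq2$.

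For $v\mid p$ the local representation is constant in $t$, so $H_v=\rH^1(K_v,V\otimes\chi)\otimes B$. Put $H_v^+=\rH^1_f(K_v,V\otimes\chi)\otimes B$. The Heegner class $z$ lies in $S=\rH^1(C_{+,+})$. By Lemma~\ref{lem:log} and Theorem~\ref{thm:MC},
\begin{equation}\label{eq:last}
2\len(H_\pp^+/B\,\loc_\pp z)=2\ord_t\cL_Q=\ord_t\cD_Q<\infty.
\end{equation}
So $S\neq0$. Since $S/tS$ embeds in $\rH^1(C_{+,+}\otimes B/t)=\rH^1_f(K,V\otimes\chi)$, this Selmer group is nonzero.

Suppose that it has dimension one. By self-duality, $C_{+,+}$ is then represented by $B\to B$. The differential is zero because $S\neq0$, so $\rH^2(C_{+,+})$ is torsion-free. Lemma~\ref{lem:PT} and \eqref{eq:last} now show that $z$ generates $S$. Hence $z$ is nonzero at $t=0$. By the norm relations, this specialization is a multiple of the Kummer class of the $\chi^{-1}$-component of a Heegner point on $E$, so that component is nonzero. The Gross--Zagier formula \cite[Thm.~1.2]{YZZ} gives $L'(E/K,\chi,1)\neq0$. By \eqref{Heeg} the sign of the functional equation is $-1$, so the order of vanishing is exactly one.
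\end{proof}

\begin{thebibliography}{BDGP}

\bibitem[BDGP]{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996).

\bibitem[BD]{BD} M.~Bertolini and H.~Darmon, \emph{Heegner points on Mumford--Tate curves}, Invent. Math. \textbf{126} (1996).

\bibitem[BDP]{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013).

\bibitem[BCS]{BCS} A.~Burungale, F.~Castella and C.~Skinner, \emph{Base change and Iwasawa main conjectures for ${\rm GL}_2$}, arXiv:2405.00270.

\bibitem[BT]{BT} A.~Burungale and Y.~Tian, \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.

\bibitem[CST]{CST} L.~Cai, J.~Shu and Y.~Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory \textbf{8} (2014).

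\bibitem[Car]{Car} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165} (1994).

\bibitem[Cas1]{Cas} F.~Castella, \emph{Exceptional zeros for Heegner points and $p$-converse to the theorem of Gross--Zagier and Kolyvagin}, arXiv preprint, September 2024.

\bibitem[Cas2]{Cas-err} F.~Castella, \emph{Erratum to ``On the $p$-part of the Birch--Swinnerton-Dyer formula for multiplicative primes''}, available on the author's webpage.

\bibitem[CGLS]{CGLS} F.~Castella, G.~Grossi, J.~Lee and C.~Skinner, \emph{On the anticyclotomic Iwasawa theory of rational elliptic curves at Eisenstein primes}, Invent. Math. \textbf{227} (2022).

\bibitem[CGS]{CGS} F.~Castella, G.~Grossi and C.~Skinner, \emph{Mazur's main conjecture at Eisenstein primes}, arXiv:2303.04373.

\bibitem[CH]{CH} F.~Castella and M.-L.~Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. \textbf{370} (2018).

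\bibitem[CLW]{CLW} F.~Castella, Z.~Liu and X.~Wan, \emph{Iwasawa--Greenberg main conjecture for nonordinary modular forms and Eisenstein congruences on ${\rm GU}(3,1)$}, Forum Math. Sigma \textbf{10} (2022); addendum on the first author's webpage.

\bibitem[CS]{CS} F.~Castella and T.~Sano, \emph{On the equivariant Heegner point main conjecture and refined conjectures of Birch--Swinnerton-Dyer type}, arXiv:2611.34704.

\bibitem[dS]{dS} E.~de~Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.

\bibitem[DD]{DD} T.~Dokchitser and V.~Dokchitser, \emph{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. \textbf{172} (2010).

\bibitem[FW]{FW} O.~Fouquet and X.~Wan, \emph{The Iwasawa Main Conjecture for universal families of modular motives}, arXiv:2107.13726.

\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on ${\rm GL}(2)$}, Ann. of Math. \textbf{142} (1995).

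\bibitem[GV]{GV} R.~Greenberg and V.~Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. \textbf{142} (2000).

\bibitem[Hid]{Hid} H.~Hida, \emph{The Iwasawa $\mu$-invariant of $p$-adic Hecke $L$-functions}, Ann. of Math. \textbf{172} (2010).

\bibitem[Hsi]{Hsi} M.-L.~Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. \textbf{19} (2014).

\bibitem[JLK]{JLK} J.~Johnson-Leung and G.~Kings, \emph{On the equivariant main conjecture for imaginary quadratic fields}, J. Reine Angew. Math. \textbf{653} (2011).

\bibitem[KY1]{KY} T.~Keller and M.~Yin, \emph{On the anticyclotomic Iwasawa theory of newforms at Eisenstein primes of semistable reduction}, arXiv:2402.12781.

\bibitem[KY2]{KY2} T.~Keller and M.~Yin, \emph{$p$-converse theorems for elliptic curves of potentially good ordinary reduction at Eisenstein primes}, arXiv:2410.23241.

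\bibitem[Kri]{Kri} D.~Kriz, \emph{Generalized Heegner cycles at Eisenstein primes and the Katz $p$-adic $L$-function}, Algebra Number Theory \textbf{10} (2016).

\bibitem[LN]{LN} A.~Lei and P.~Neamti, \emph{Anticyclotomic Iwasawa theory at potentially ordinary primes}, arXiv:2611.03195.

\bibitem[Nek1]{Nek06} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[Nek2]{Nek07} J.~Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in: $L$-functions and Galois representations, LMS Lecture Note Ser. \textbf{320} (2007).

\bibitem[OA]{OA} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, September 2026, github.com/openai/math.

\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques, th\'eorie d'Iwasawa et points de Heegner}, Bull. Soc. Math. France \textbf{115} (1987).

\bibitem[Rib]{Rib} K.~Ribet, \emph{Congruence relations between modular forms}, Proc. ICM (Warsaw, 1983).

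\bibitem[Rub]{Rub} K.~Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. \textbf{103} (1991).

\bibitem[SZ]{SZ} C.~Skinner and W.~Zhang, \emph{Indivisibility of Heegner points in the multiplicative case}, arXiv preprint, 2014.

\bibitem[Swe]{Swe} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv preprint, 2020.

\bibitem[Ven]{Ven} R.~Venerucci, \emph{On the $p$-converse of the Kolyvagin--Gross--Zagier theorem}, Comment. Math. Helv. \textbf{91} (2016).

\bibitem[YZ]{YZ} X.~Yan and X.~Zhu, \emph{Main conjectures for non-CM elliptic curves at good ordinary primes}, arXiv preprint, 2024.

\bibitem[YZZ]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. \textbf{184} (2013).

\bibitem[Zha]{Zha} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. \textbf{2} (2014).

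\end{thebibliography}

\end{document}
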